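\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb, amsmath, amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\bbA}{\mathbb A}
\newcommand{\bbB}{\mathbb B}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbF}{\mathbb F}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bG}{\mathbf G}
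\newcommand{\bK}{\mathbf K}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\Frob}{\operatorname{Frob}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title{Ihara's Reciprocity Law for Unitary Shimura Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Shimura varieties, supersingular points, fundamental
groups, non-abelian reciprocity}

\begin{abstract}
We classify the \'etale covers of a Harris--Taylor Shimura variety
over a finite field in which every supersingular point splits
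completely, extending Ihara's reciprocity law from curves to all
dimensions. From dimension two on, we show that all the supersingular
points split as soon as three quarters of them do.
\end{abstract}

\maketitle

\section{Introduction and notation}

The reduction of a Shimura curve at a good prime $\mathfrak p$ has a
model, over the quadratic extension of the residue field, on which the
supersingular points are rational. Ihara discovered that the
unramified covers of this model in which these points split completely
obey a non-abelian reciprocity law. They correspond to the subgroups
of finite index of a lattice in
$\PSL_2(\bbR)\times\PSL_2(F_{\mathfrak p})$. Modular curves were
treated in \cite{Ih1}, where the congruence subgroup property of
$\SL_2(\bbZ[1/p])$ shows in addition that all such covers are modular.
For Shimura curves see \cite{IM, Ih2} and the survey \cite{Ih3}.

The other part of Ihara's theory, which describes points by conjugacy
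classes, has been carried over to higher dimension (\cite{Ko}; see
also \cite{Ic}). As far as we know the reciprocity law has not. In
real rank at least two the congruence subgroup property, where it is
available, already describes all covers. The essential case is
therefore that of ball quotients, which can have positive first Betti
number (\cite{Ka}) and hence many non-congruence covers.

Here we prove the reciprocity law for the ball quotients of \cite{HT},
of any dimension $n-1$, at the split primes. The covers in question
are classified by a lattice in $\SU(1,n-1)\times\SL_n(F_w)$, with no
restriction on their degree (Theorem~\ref{main}). We then prove a
result which is particular to $n\geq3$. In any irreducible Artin
representation, the supersingular Frobenius elements either act by a
common scalar or have small average trace, with a bound independent of
the representation and of the level (Theorem~\ref{gap}). In the last
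section we combine these two theorems with a recent result of
Rapinchuk \cite{Ra} and conclude that the covers are congruence
covers. Only that section uses the Margulis--Platonov property.

Gluing covers along the supersingular points and then appealing to an
amalgam is Ihara's method. The use of a lifting of Frobenius to prove
good reduction goes back to \cite{IM}. The new point is that in higher
dimension the gluing can be done on a configuration of $n$ curves at
Iwahori level. Two of these curves lie on a surface on which their
self-intersections are small, and there we use the Hodge index theorem
on a cover, somewhat as in \cite{No}.

Throughout, a {\em cover} is a finite \'etale morphism, not
necessarily connected. We write $\bbA_f$ for the finite ad\`eles of
$\bbQ$ and $\widehat\Gamma$ for the profinite completion of a group
$\Gamma$. We fix an integer $n\geq3$, a totally real field $F^+$ and
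an imaginary quadratic field $E$, and we put $F=EF^+$. Complex
conjugation is denoted by $c$, and the unit ball of $\bbC^{n-1}$ by
$\bbB$.

\section{Reduction of unitary Shimura varieties}
\label{reduction}

Let $B$ be a central simple $F$-algebra of dimension $n^2$ with a
positive involution of the second kind. We assume either that $B$ is a
division algebra, or that $B=M_n(F)$ and $F^+\neq\bbQ$. Let $G/\bbQ$
be the group of unitary similitudes of an alternating hermitian
pairing on $V=B$, of signature $(1,n-1)$ at one real place of $F^+$
and $(0,n)$ at the others (\cite[I.7]{HT}, \cite[\S2]{TY}). Its
derived group is the restriction of scalars of a simply connected
group $G_1/F^+$. Let $Z_G$ be the center of $G$, and let $\nu:G\to T$
be the quotient by the derived group.

Let $w$ be a finite place of $F$ which splits $B$ and whose residue
characteristic splits in $E$, say $p=uu^c$ with $w|u$. We call such a
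place {\em split}. Let $\cO$ be the ring of integers of $F_w$, let
$\varpi$ be a uniformizer, and let $q=p^f$ be the order of the residue
field. We have
\[
G(\bbQ_p)=\bbQ_p^\times\times\GL_n(F_w)\times
\prod_{w'|u,\ w'\neq w}(B_{w'}^{\rm op})^\times .
\]
We take a level $U=U^w\times\GL_n(\cO)$ with
$U^w=U^p\times\bbZ_p^\times\times\prod U_{w'}$. Here the $U_{w'}$ are
principal congruence subgroups of maximal orders, and $U^p$ lies in a
principal congruence subgroup of level $\geq3$ prime to $p$. In
particular the elements of $G(\bbQ)\cap U^pG(\bbQ_p)$ are neat.

The corresponding moduli scheme $\cM$ of abelian varieties is smooth
and projective over $\cO$, of relative dimension $n-1$. If $A$ is the
universal abelian scheme, then $A[w^\infty]=\cG^{\oplus n}$ for a
one-dimensional Barsotti--Tate $\cO$-module $\cG$ of height $n$, and
the other factors of $A[u^\infty]$ are \'etale. Let $M$ be the fiber
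of $\cM$ over $\bbF=\ov\bbF_q$. We recall some standard facts from
\cite[II.1, III.4]{HT} and \cite[\S3]{TY}. In these references $B$ is
a division algebra, but for the facts below this matters only for
projectivity; for $B=M_n(F)$ see \cite[\S5.2]{Sh}.

\smallskip
A) Let $M^{[h]}$ be the reduced closed subscheme on which the \'etale
height of $\cG$ is at most $h$. It is smooth of pure dimension $h$,
being cut out in each completed local ring of $M$ by $n-1-h$
Lubin--Tate coordinates. Points of \'etale height $0$ are called {\em
supersingular}, and points of \'etale height $n-1$ {\em ordinary}.

\smallskip
B) Let $x$ be a point of $\cM$ with values in an $\cO$-scheme, and let
$\cK\subset\cG_x$ be a finite flat $\cO$-submodule. Modifying $A_x$ at
$w$, and dually at $w^c$, gives a point $x/\cK$ with
$\cG_{x/\cK}=\cG_x/\cK$. This is compatible with base change and with
successive quotients. The maps $\delta:x\mapsto x/\cG[\varpi]$ and
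$\delta_0:A\mapsto A/A[u^c]$ are automorphisms of $\cM$ of finite
order, given by elements of $Z_G(\bbQ_p)$.

\smallskip
C) Let $\cI$ classify points $x$ of $\cM$ together with a chain
\[
0=\cK_0\subset\cK_1\subset\dots\subset\cK_n=\cG_x[\varpi]
\]
of finite flat $\cO$-submodules, $\cK_j$ of order $q^j$. Then $\cI$ is
finite and flat over $\cM$ and strictly semistable over $\cO$. Its
special fiber is the union of $n$ smooth divisors meeting
transversally, the $i^{\rm th}$ being the zero scheme of the map
induced on Lie algebras by $\cG/\cK_{i-1}\to\cG/\cK_i$
(\cite[Proposition 3.4]{TY} and its proof).

\smallskip
Define $\pi_j:\cI\to\cM$ by $\pi_j=x/\cK_j$ for $0\leq j\leq n$, and
for all $j\in\bbZ$ by $\pi_{j+n}=\delta\pi_j$. Shifting the chain is
an automorphism of $\cI$, so each $\pi_j$ is finite and flat. A
one-dimensional formal group over $\bbF$ has only one subgroup scheme
of order $q^j$. Hence
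\begin{equation}
\label{single}
\text{a supersingular point has exactly one preimage under each }\pi_j.
\end{equation}

Let $\Theta:M\to M$ be the quotient by the kernel of the $q$-power
Frobenius of $\cG$. The Frobenius endomorphism $\Fr$ of $M$ over
$\bbF_q$ divides $A$ by its whole Frobenius kernel, so
$\Fr=\delta_0^f\Theta$. Put
\begin{equation}
\label{twist}
\Phi=\delta^{-1}\Theta^n=\delta^{-1}\delta_0^{-fn}\Fr^n .
\end{equation}
This is the Frobenius endomorphism of a twisted form of $M$ over
$\bbF_{q^n}$, and from now on rationality over $\bbF_{q^n}$ refers to
this form. At a supersingular point the kernel of the $q^n$-power
Frobenius of $\cG$ is $\cG[\varpi]$. Thus {\em all the supersingular
points are rational over $\bbF_{q^n}$}.

Set $\omega=(\Lie\cG)^\vee$. We will use the Hasse invariants of
\cite{It}:

\begin{lemma}
\label{hasse}
The line bundle $\omega$ is ample on $M$. For $h\geq1$, the set
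$M^{[h-1]}$ is the zero locus on $M^{[h]}$ of a section of a positive
power of $\omega$.
\end{lemma}
\begin{proof}
Put $P=A[u^\infty]$, so that $A[p^\infty]=P\times P^\vee$ and
$\omega_P=\omega^{\oplus n}$. Let
$L=\det\omega_P\otimes(\det\omega_{P^\vee})^{-1}$. The Hodge and the
conjugate filtrations identify the determinant of the de Rham module
of $P$ with $L$ and with $L^p$ respectively, so $L$ is torsion. The
Hodge bundle of $A$, which is ample, therefore agrees with
$\omega^{2n}$ up to torsion.

Over $M^{[h]}$, multiplication by $\varpi$ on the formal part of $\cG$
has the form $at^{q^{n-h}}+\cdots$. The coefficient $a$ is a section
of $\omega^{q^{n-h}-1}$, and it vanishes exactly on $M^{[h-1]}$.
\end{proof}

In particular every connected component of $M$ contains a
supersingular point, and so is preserved by $\Phi$.

\section{The connected component and its covers}
\label{component}

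Let $W$ be the completion of the maximal unramified extension of
$\cO$, and let $\Omega$ be an algebraic closure of $W[1/p]$. Identify
$\Omega$ with $\bbC$ compatibly with the embedding of $F$ as the
reflex field. Then $\cM(\bbC)$ is a union of $|\ker^1(\bbQ,G)|$ copies
of $G(\bbQ)\backslash(\bbB\times G(\bbA_f)/U)$ (\cite[\S8]{Ko}). Set
\[
\Gamma=G_1(F^+)\cap\bigl(U^w\times\GL_n(F_w)\bigr).
\]
This is a torsion-free lattice in $\SU(1,n-1)\times\SL_n(F_w)$. By
strong approximation it is dense in $\SL_n(F_w)$. So is each of its
subgroups of finite index, since $\SL_n(F_w)$ has no proper subgroup
of finite index.

Let $\cL_j$ be the set of $\cO$-lattices $\Lambda\subset F_w^n$ of
generalized index $[\Lambda:\cO^n]=q^j$. Let $\cF$ be the set of
chains $\Lambda_0\subset\dots\subset\Lambda_n=\varpi^{-1}\Lambda_0$
with $\Lambda_j\in\cL_j$. The group $\Gamma$ is transitive on each
$\cL_j$ and on $\cF$. Suppose that
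$\gamma\in G(\bbQ)\cap(U^w\times\GL_n(F_w))$ preserves $\cL_j$. Then
$\nu(\gamma)$ lies in a compact subgroup of $T(\bbA_f)$. As $T(\bbQ)$
is discrete in $T(\bbA_f)$ and $\gamma$ is neat, we get
$\nu(\gamma)=1$, that is, $\gamma\in\Gamma$. Consequently there are
connected components $\cX_j$ of $\cM_W$ and $\cZ$ of $\cI_W$ with
\[
\cX_j(\bbC)=\Gamma\backslash(\bbB\times\cL_j),\qquad
\cZ(\bbC)=\Gamma\backslash(\bbB\times\cF).
\]
The lattice is the Tate module of $\cG$. Thus
$\pi_j(z,\Lambda_\bullet)=(z,\Lambda_j)$ and
$\delta(z,\Lambda)=(z,\varpi^{-1}\Lambda)$, and
$\cZ=\pi_j^{-1}(\cX_j)$ for every $j$.

Write $X_j$ and $Z$ for the special fibers. Our object of study is
$X=X_0$, with its structure over $\bbF_{q^n}$. Let $S$ be its set of
supersingular points. By \eqref{single} we may also view $S$ as a
subset of $Z$.

Let $D_1,\dots,D_n\subset Z$ be the divisors of C), and put
$\omega_j=\pi_j^*\omega$. Over $D_i$ the kernel of
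$\cG/\cK_{i-1}\to\cG/\cK_i$ is the Frobenius kernel. Hence
\begin{equation}
\label{onD}
\pi_i=\Theta\pi_{i-1}\quad\text{and}\quad
\omega_i\simeq\omega_{i-1}^{\,q}\qquad\text{on }D_i .
\end{equation}
In particular $\Theta(X_j)=X_{j+1}$. By C), and because
$\cG/\cG[\varpi]\simeq\cG$, we also have
\begin{equation}
\label{classD}
\cO_\cZ(D_i)\simeq\omega_{i-1}\otimes\omega_i^{-1},\qquad
\omega_n\simeq\omega_0 .
\end{equation}
For a non-empty $J\subset\{1,\dots,n\}$ the intersection
$D_J=\bigcap_{i\in J}D_i$ is smooth of pure dimension $n-|J|$. A point
of \'etale height $h$ lies on exactly $n-h$ of the $D_i$. Consider the
curves
\[
C_m=\bigcap_{i\neq m}D_i\quad(1\leq m\leq n),\qquad
C=C_1\cup\dots\cup C_n .
\]
Any two of the $C_m$ meet exactly in $S$. For $0\leq j\leq n$ define
\[
\theta_j=\delta^{-1}\Theta^{n-j}:X_j\to X,\qquad
\psi_j=\theta_j\pi_j:Z\to X .
\]
Then $\psi_0=\Phi\pi_0$ and $\psi_n=\pi_0$, while \eqref{onD} says
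that $\psi_i=\psi_{i-1}$ on $D_i$. This gives the basic relation
\begin{equation}
\label{basic}
\psi_j|_{C_m}=
\begin{cases}
\Phi\pi_0&\text{if }j<m,\\
\pi_0&\text{if }j\geq m.
\end{cases}
\end{equation}

We need two lemmas on covers. Recall that for a morphism of connected
schemes, pullback of covers is fully faithful if and only if it
preserves connectedness, if and only if the induced map on fundamental
groups is onto.

\begin{lemma}
\label{ramified}
Let $P'\to P$ be a finite surjective morphism of connected normal
noetherian schemes, and suppose that some geometric fiber consists of
one point. Then pullback of covers from $P$ to $P'$ is fully faithful.
\end{lemma}
\begin{proof}
Let $Y\to P$ be a connected cover. It is irreducible. Each connected
component of $Y\times_PP'$ is finite and dominant over $Y$, so it maps
onto $Y$. Some geometric point of $Y$ has a single preimage, and
therefore there is only one component.
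\end{proof}

\begin{lemma}
\label{lefschetz}
a) If $0<|J|<n$, then $D_J$ is connected, and pullback of covers by
$\pi_0:D_J\to X$ is fully faithful.

b) Restriction of covers from $Z$ to $C$ is fully faithful.
\end{lemma}
\begin{proof}
We use that an effective ample divisor on a normal projective variety
of dimension $\geq2$ is connected (\cite[III.7.9]{Ha}).

a) Put $X^{[h]}=X\cap M^{[h]}$. By A), Lemma~\ref{hasse} and
descending induction on $h$, every connected cover of $X$ remains
connected over $X^{[h]}$ for $h\geq1$. In particular $X^{[h]}$ is
irreducible. Take $h=n-|J|$. Each component of $D_J$ is finite over
$X^{[h]}$ and has dimension $h$, so it maps onto $X^{[h]}$. By
\eqref{single} there is only one component, and Lemma~\ref{ramified}
applies to $D_J\to X^{[h]}$.

b) Morphisms between two covers are the sections of a third. So we
must show that a section over $C$ of a cover of $Z$ extends uniquely
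to $Z$. Let $Z^{[h]}$ be the union of the $D_J$ of dimension $h$. Then
$Z^{[1]}=C$ and $Z^{[n-1]}=Z$.

Suppose a section is given over $Z^{[h-1]}$, with $h\geq2$, and let
$D_J$ have dimension $h$. By Lemma~\ref{hasse} and the finiteness of
$\pi_0$, the set $D_J\cap Z^{[h-1]}$ supports an effective ample
divisor of $D_J$. Its preimage in any connected cover of $D_J$ is
therefore connected, so the section extends uniquely to $D_J$. Two
distinct such $D_J$ meet only inside $Z^{[h-1]}$, so the extensions
agree where they overlap. The union of their images is open and closed
in the cover restricted to $Z^{[h]}$, and has degree one. It is the
required section.
\end{proof}

Finally, covers of a proper $W$-scheme are equivalent to covers of its
special fiber. The resulting functor from covers of $X_j$ to covers of
$\cX_j(\bbC)$ is fully faithful (\cite[X.2]{SGA}). We call it {\em
lifting}.

\section{Split covers}
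\label{split}

A cover of $X$ defined over $\bbF_{q^n}$ amounts to a cover $Y\to X$
together with a map $\Phi_Y:Y\to Y$ above $\Phi$ which is bijective on
fibers. We call it {\em split} if every point of $S$ splits completely
in it, that is, if $\Phi_Y$ fixes every point above $S$. A morphism of
covers of $X$ is determined by its effect on one fiber. Hence a cover
of $X$ has at most one split structure, and all morphisms between
split covers are defined over $\bbF_{q^n}$.

To a finite $\Gamma$-set $Q$ we attach the covers
\[
Y_j(Q)=\Gamma\backslash(\bbB\times\cL_j\times Q)\longrightarrow
\cX_j(\bbC).
\]
They all pull back to $\Gamma\backslash(\bbB\times\cF\times Q)$. This
gives isomorphisms
\[
\iota_j:\pi_j^*Y_j(Q)\longrightarrow\pi_{j+1}^*Y_{j+1}(Q).
\]
Also $\delta$ extends to an isomorphism $Y_j(Q)\to Y_{j+n}(Q)$, and
\begin{equation}
\label{cycle}
\delta^{-1}\iota_{n-1}\cdots\iota_1\iota_0=1\qquad
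\text{on }\pi_0^*Y_0(Q).
\end{equation}

\begin{theorem}
\label{main}
a) For every finite $\Gamma$-set $Q$, the cover $Y_0(Q)$ is the
lifting of a split cover $Y(Q)$ of $X$.

b) The functor $Q\mapsto Y(Q)$ is an equivalence between finite
$\Gamma$-sets and split covers. Thus the quotient of
$\pi_1(X/\bbF_{q^n})$ by the closed normal subgroup generated by the
Frobenius elements of the supersingular points is isomorphic to
$\widehat\Gamma$.
\end{theorem}
\begin{proof}
a) Write $Y_j=Y_j(Q)$. We view it as an algebraic cover over $\Omega$,
and proceed in three steps.

I) We first show that $Y_j$ is trivial on the ordinary residue discs.
Let $x\in X_j(\bbF)$ be ordinary. Let
$R_x\simeq W[[t_1,\dots,t_{n-1}]]$ be the completed local ring of
$\cX_j$ at $x$, and let $\Delta_x$ be the corresponding open unit
polydisc over the completion of $\Omega$.

Over $R_x$ the group $\cG[\varpi]$ is an extension of the constant
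module $(\cO/\varpi)^{n-1}$ by its connected part, which has order
$q$. A full flag in the constant module gives a chain beginning with
the connected part. This chain defines $\sigma:\Spec R_x\to\cZ$ such
that $\pi_j\sigma$ is the natural map and $\wt\Theta=\pi_{j+1}\sigma$
lifts $\Theta$. Pulling $\iota_j$ back by $\sigma$ we get
$Y_j\simeq\wt\Theta^*Y_{j+1}$ on $\Delta_x$.

Choose $m\geq1$ with $\Phi^m(x)=x$, and put
$\Psi=(\delta^{-1}\wt\Theta^n)^m$. This is an endomorphism of
$\operatorname{Spf}R_x$ lifting $\Phi^m$, and
\begin{equation}
\label{invariance}
Y_j\simeq\Psi^*Y_j\qquad\text{on }\Delta_x .
\end{equation}
Since $\Phi^m$ is a Frobenius endomorphism, the series $\Psi^*t_i$ lie
in $(\varpi)+(t_1,\dots,t_{n-1})^2$. By Hensel's lemma $\Psi$ has a
unique fixed point $\wt x$ with values in $W$, and we move it to the
origin. Then
\[
|\Psi(t)|\leq\max(|\varpi|\,|t|,\,|t|^2)\qquad(t\in\Delta_x).
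\]
So each closed polydisc of radius $<1$ is carried by some iterate of
$\Psi$ into any given neighborhood of the origin. On a small enough
neighborhood $Y_j$ is trivial, by the implicit function theorem. By
\eqref{invariance} it is trivial on each of these closed polydiscs,
and hence on $\Delta_x$.

II) Next we show that $Y_j$ has good reduction. It is defined over a
finite extension of $W[1/p]$, with ring of integers $W'$ say. Let
$\cY$ be the normalization of $\cX_j\otimes W'$ in $Y_j$. By Epp's
theorem on elimination of wild ramification (\cite{Ep}), we may
enlarge $W'$ so that the special fiber of $\cY$ is generically
reduced. Then $\cY$ is smooth over $W'$ at all the points above a
dense open subset of $X_j$.

Choose an ordinary $x$ in this subset. The preimage of $\Delta_x$ is a
disjoint union of open polydiscs, one for each point of $\cY$ above
$x$. By I) there are $|Q|$ such points. The map
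$\cY\to\cX_j\otimes W'$ has degree $|Q|$, and it is flat above $x$
because both schemes are regular there. Hence it is \'etale above $x$,
and so above the generic point of $X_j$. By purity of the branch locus
(\cite[X.3]{SGA}) it is \'etale everywhere. Thus $Y_j$ is the lifting
of a cover $\ov Y_j$ of $X_j$.

III) It remains to construct the split structure. Enlarge $W'$ so that
$\iota_0,\dots,\iota_{n-1}$ are defined over $W'[1/p]$. The scheme
$\cZ\otimes W'$ is normal by C). So these isomorphisms extend over it,
and they specialize to isomorphisms
$\pi_j^*\ov Y_j\to\pi_{j+1}^*\ov Y_{j+1}$ over $Z$ which still satisfy
\eqref{cycle}.

By \eqref{onD}, the restriction of $\iota_j$ to $D_{j+1}$ is an
isomorphism $\pi_j^*\ov Y_j\to\pi_j^*\Theta^*\ov Y_{j+1}$. By
\eqref{single} and Lemma~\ref{lefschetz} a), Lemma~\ref{ramified}
applies to $\pi_j:D_{j+1}\to X_j$. Hence this isomorphism comes from a
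map $\Theta_Y:\ov Y_j\to\ov Y_{j+1}$ above $\Theta$. Put
$Y(Q)=\ov Y_0$ and $\Phi_Y=\delta^{-1}\Theta_Y^n$.

A supersingular point lies on all the $D_i$ at once. On the fiber
above it $\Phi_Y$ is therefore
$\delta^{-1}\iota_{n-1}\cdots\iota_0$, which is the identity. This
proves a).

\smallskip
b) Fix a chain $\Lambda_\bullet\in\cF$, and let $\Gamma_j$ be the
stabilizer of $\Lambda_j$ in $\Gamma$. Then $\Gamma_j$ is the
fundamental group of $\cX_j(\bbC)$, and $\Gamma_n=\Gamma_0$. The
functor $Q\mapsto Y_0(Q)$ is restriction to $\Gamma_0$. Subgroups of
finite index of $\Gamma$ are dense in $\SL_n(F_w)$, so $\Gamma_0$ maps
onto every finite quotient of $\Gamma$. Hence our functor is fully
faithful.

Now let $Y$ be a split cover, and let $1\leq j\leq n$. Using
\eqref{basic}, define an isomorphism $\pi_0^*Y\to\psi_j^*Y$ over each
$C_m$ by taking the identity if $m\leq j$, and $\Phi_Y$ if $m>j$. The
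curves meet only in $S$, and there the two prescriptions agree, {\em
because $Y$ is split}. We get an isomorphism over $C$. By
Lemma~\ref{lefschetz} b) it extends to an isomorphism
\[
\kappa_j:\pi_0^*Y\longrightarrow\psi_j^*Y=\pi_j^*(\theta_j^*Y)
\]
over $Z$. Lift the cover $\theta_j^*Y$ to $\cX_j$, and lift $\kappa_j$
to $\cZ$.

Choose $z\in\bbB$, and let $Q$ be the fiber of the lifting of $Y$ at
$(z,\Lambda_0)$. Through $\kappa_j$, the monodromy of the lifting of
$\theta_j^*Y$ becomes an action $\rho_j$ of $\Gamma_j$ on $Q$. The
action $\rho_n$ is the monodromy of the lifting of $Y$ itself.

We claim that $\rho_i=\rho_j$ on $\Gamma_i\cap\Gamma_j$ for
$1\leq i<j\leq n$. Consider the scheme of pairs $(x,\cK)$, with $x$ in
$\cX_i$ and $\cK\subset\cG_x[\varpi]$ a finite flat $\cO$-submodule of
order $q^{j-i}$. It is projective with finite fibers over $\cX_i$,
hence finite. Its complex points are
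$(\Gamma_i\cap\Gamma_j)\backslash\bbB$. Let $\cN$ be the normalization
of the closure of its generic fiber. The maps $\pi_i$ and $\pi_j$ both
factor through a finite surjection $\cZ\to\cN$. By \eqref{single} and
Lemma~\ref{ramified}, the isomorphism $\kappa_j\kappa_i^{-1}$ descends
to $\cN$. This proves the claim.

The group $\Gamma$ acts on the Bruhat--Tits building of $\SL_n(F_w)$.
It preserves types and is transitive on chambers, so the chamber
$\Lambda_\bullet$ is a strict fundamental domain. The building is
simply connected. Therefore $\Gamma$ is the sum of
$\Gamma_1,\dots,\Gamma_n$ amalgamated along their pairwise
intersections (\cite[II.12]{BH}). By the claim the $\rho_j$ extend to
an action of $\Gamma$ on $Q$, and then $Y\simeq Y(Q)$.
\end{proof}

The proof also gives the decomposition law for the ordinary points.
Let $x\in X(\bbF)$ be ordinary, of degree $m$ over $\bbF_{q^n}$, and
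represent the point $\wt x$ of step I) by
$(z,\Lambda)\in\bbB\times\cL_0$. Let $\Lambda'\supset\Lambda$ be the
lattice which corresponds to the connected part of
$\cG_{\wt x}[\varpi^{nm}]$. Since $\Psi$ fixes $\wt x$, there is a
unique $\gamma_x\in\Gamma$ with $\gamma_xz=z$ and
$\gamma_x(\varpi^m\Lambda')=\Lambda$.

\begin{corollary}
Identify the fiber of $Y(Q)$ at $x$ with $Q$ by means of
$(z,\Lambda)$. Then the Frobenius $\Phi_Y^m$ acts on it as $\gamma_x$.
\end{corollary}
\begin{proof}
The reduction of the map $\sigma$ of step I) lands in $D_{j+1}$, so
$\sigma^*\iota_j$ lifts $\Theta_Y$. Hence $\Phi_Y^m$ sends the class
of $(z,\Lambda,a)$ to the class of $(z,\varpi^m\Lambda',a)$, which is
the class of $(z,\Lambda,\gamma_xa)$.
\end{proof}

\section{Distribution of the supersingular Frobenius elements}
\label{distribution}

We now turn to covers which are not split. Set
\[
\eps=\frac{q^{(n-2)/2}}{1+q+\dots+q^{n-2}} .
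\]
The inequality of the arithmetic and geometric means gives
$\eps<1/(n-1)$, and clearly $\eps<q^{1-n/2}$. For $x\in S$ let
$\Frob_x$ be its Frobenius class in $\pi_1(X/\bbF_{q^n})$.

\begin{theorem}
\label{gap}
Let $\chi$ be the character of an irreducible complex representation
of a finite quotient of $\pi_1(X/\bbF_{q^n})$. Then either all the
$\Frob_x$, $x\in S$, act by one and the same scalar, or
\[
\Bigl|\frac1{|S|}\sum_{x\in S}\chi(\Frob_x)\Bigr|\leq\eps\,\chi(1).
\]
\end{theorem}
\begin{proof}
Let $\Sigma=D_3\cap\dots\cap D_n$. By Lemma~\ref{lefschetz} it is a
connected smooth projective surface. It contains the connected curves
$C_1=\Sigma\cap D_2$ and $C_2=\Sigma\cap D_1$, which cross
transversally at the points of $S$. We begin with their
self-intersections.

\begin{lemma}
\label{selfint}
On $\Sigma$ we have $(C_1\cdot C_1)(C_2\cdot C_2)=\eps^2|S|^2$.
\end{lemma}
\begin{proof}
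We use \eqref{onD} and \eqref{classD}. Let $a$ be the degree of
$\omega_1$ on $C_1$. On this curve $\omega_2$ has degree $qa$, and
$\omega_0\simeq\omega_n$ has degree $q^{n-1}a$. Hence
\[
|S|=D_1\cdot C_1=(q^{n-1}-1)a,\qquad
C_1\cdot C_1=D_2\cdot C_1=(1-q)a .
\]
Let $b$ be the degree of $\omega_2$ on $C_2$. On this curve
$\omega_0\simeq\omega_n$ has degree $q^{n-2}b$, and $\omega_1$ has
degree $q^{n-1}b$. Hence
\[
|S|=D_2\cdot C_2=(q^{n-1}-1)b,\qquad
C_2\cdot C_2=D_1\cdot C_2=q^{n-2}(1-q)b .
\]
The product of the two self-intersections is
$q^{n-2}(q-1)^2|S|^2/(q^{n-1}-1)^2$, as asserted.
\end{proof}

Suppose first that our representation is reducible on the geometric
fundamental group. The quotient by that group is procyclic. By
Clifford theory the restriction is then multiplicity free, and an
element of degree one permutes its constituents cyclically. So
$\chi(\Frob_x)=0$ for all $x\in S$, and we are done.

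We may therefore assume that the representation gives an irreducible
local system $\cV$ on $X$, of rank $d=\chi(1)$ and with finite
monodromy. Give it an invariant hermitian metric. The structure over
$\bbF_{q^n}$ is an isometry $\varphi:\cV\to\Phi^*\cV$, whose stalk at
$x\in S$ is $\Frob_x$. On $\Sigma$ consider
\[
\cW=\Hom(\pi_0^*\cV,\psi_1^*\cV),
\]
with the metric $\langle e,e'\rangle=\operatorname{Tr}(e'^*e)$. By
\eqref{basic} it has the section $e_1=1$ over $C_1$ and the section
$e_2=\varphi$ over $C_2$. They satisfy
\[
\langle e_1,e_1\rangle=\langle e_2,e_2\rangle=d,\qquad
\langle e_2,e_1\rangle=\chi(\Frob_x)\quad\text{at }x\in S .
\]

Suppose that $\cW$ has a non-zero global section $e$. By
Lemma~\ref{lefschetz} a), the system $\pi_0^*\cV$ is irreducible on
each $C_i$. Schur's lemma gives $e=\lambda_ie_i$ on $C_i$, with
$\lambda_i\neq0$. Then every $\Frob_x$ acts as $\lambda_1/\lambda_2$,
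which is the first alternative.

Suppose now that $\cW$ has no such section. Choose a connected Galois
cover $\Sigma'\to\Sigma$, with group $H$, on which $\cW$ becomes
constant. Let $W_0$ be its space of sections there, so that
$W_0^H=0$. For $i=1,2$ put
\[
\xi_i=\sum_{C'}[C']\otimes e_i|_{C'}\ \in\
\NS(\Sigma')_\bbR\otimes_\bbR W_0,
\]
where $C'$ runs over the connected components of the preimage of
$C_i$. The intersection form and the metric on $W_0$ define a
hermitian form on this space. The components above a given $C_i$ are
disjoint, and so
\[
(\xi_i,\xi_i)=|H|\,d\,(C_i\cdot C_i),\qquad
(\xi_2,\xi_1)=|H|\sum_{x\in S}\chi(\Frob_x).
\]

Let $L$ be the pullback to $\Sigma'$ of an ample class. The vector
$\sum_{C'}(L\cdot C')\,e_i|_{C'}$ of $W_0$ is $H$-invariant, so it is
zero. Thus $\xi_1$ and $\xi_2$ lie in $L^\perp\otimes W_0$, where the
form is negative definite by the Hodge index theorem. The
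Cauchy--Schwarz inequality gives
\[
\Bigl|\sum_{x\in S}\chi(\Frob_x)\Bigr|^2\leq
d^2\,(C_1\cdot C_1)(C_2\cdot C_2),
\]
and Lemma~\ref{selfint} finishes the proof.
\end{proof}

\begin{corollary}
\label{most}
a) Let $Y\to X$ be a connected Galois cover over $\bbF_{q^n}$ with
group $H$. Let $N\subset H$ be the normal subgroup generated by the
$\Frob_x$, $x\in S$. Then the proportion of points of $S$ which split
completely in $Y$ is at most
\[
\eps+\frac{1-\eps}{|N|} .
\]

b) Let $Y\to X$ be any cover over $\bbF_{q^n}$. If more than
$(1+\eps)|S|/2$ supersingular points split completely in $Y$, then $Y$
is split. In particular this is so if three quarters of them split
completely.
\end{corollary}
\begin{proof}
a) We may assume that some point of $S$ splits completely. The first
alternative of Theorem~\ref{gap} then holds only for the irreducible
characters of $H/N$. The proportion in question is
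\[
\frac1{|H|}\sum_\chi\chi(1)\cdot\frac1{|S|}\sum_{x\in S}\chi(\Frob_x)
\ \leq\ \frac{|H/N|+\eps\,(|H|-|H/N|)}{|H|} .
\]

b) Apply a) to the Galois closure of $Y$, in which the same points
split completely. We get $|N|<2$. The last assertion follows since
$\eps<1/2$.
\end{proof}

\section{Congruence covers}

Shrinking $U^w$ gives connected split covers of $X$. We call these and
their quotients {\em congruence covers}. Under Theorem~\ref{main} they
correspond to the congruence subgroups of $\Gamma$. In this section we
assume the Margulis--Platonov property:

\begin{itemize}
\item[(MP)] Every non-central normal subgroup of $G_1(F^+)$ is the
preimage of an open normal subgroup of $\prod G_1(F^+_v)$, where $v$
runs over the finite places at which $G_1$ is anisotropic.
\end{itemize}

\noindent
This is classical for $B=M_n(F)$ (\cite[Ch.~9]{PR}). A proof in
general is given in the preprint \cite{OA}. We use (MP) only through
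the following case of the main theorem of \cite{Ra}:

\begin{itemize}
\item[(R)] Assume (MP). Let $\cP$ be a set of finite places of $F^+$
of positive Dirichlet density, all of which split in $F$ and are
isotropic for $G_1$. Then every subgroup of finite index of a
$\cP$-arithmetic congruence subgroup of $G_1(F^+)$ is a congruence
subgroup.
\end{itemize}

\begin{theorem}
\label{cong}
Assume {\rm (MP)}. For a connected cover $Y$ of $X$ over $\bbF_{q^n}$
the following are equivalent:
\begin{enumerate}
\item[(i)] $Y$ is a congruence cover;
\item[(ii)] every supersingular point splits completely in $Y$;
\item[(iii)] more than $(1+\eps)|S|/2$ supersingular points split
completely in $Y$.
\end{enumerate}
\end{theorem}

The proof applies the previous sections at a second split place $r$ of
$F$, of large residue characteristic $\ell$. At such a place the
varieties $\cX_j(\bbC)$ and $\cZ(\bbC)$ all have good reduction of the
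kind described in Section~\ref{reduction}. Denote their reductions by
$X'_j$ and $Z'$. The maps $\pi_j:Z'\to X'_j$ are now \'etale.

\begin{lemma}
\label{transitive}
The supersingular points of $Z'$ form a single class for the
equivalence relation generated by having the same image under one of
$\pi_0,\dots,\pi_{n-1}$.
\end{lemma}
\begin{proof}
Consider the whole moduli scheme of which $Z'$ is a component, and let
$U'$ be its level. Put $T(\bbQ)^+=T(\bbQ)\cap T(\bbR)^0$. By
\cite[\S2]{De} the number of its connected components is
\begin{equation}
\label{count}
|\ker^1(\bbQ,G)|\cdot
\bigl|T(\bbQ)^+\backslash T(\bbA_f)/\nu(U')\bigr| .
\end{equation}
By \cite[Theorem 6.30]{RZ} its supersingular points form
$|\ker^1(\bbQ,G)|$ copies of $I(\bbQ)\backslash I(\bbA_f)/U''$,
compatibly with changes of level at $w$. Here $I$ is an inner form of
$G$ which is compact modulo the center at infinity. The groups
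$I(\bbA_f)$ and $U''$ are obtained from $G(\bbA_f)$ and $U'$ on
replacing the factors at $r$ by the multiplicative group of a division
algebra and by its maximal compact subgroup.

The stabilizers of the $\Lambda_j$ in $\GL_n(F_w)$ generate the group
of elements with unit determinant. So our equivalence classes in each
copy are the double cosets modulo $I(\bbQ)$ and $U''\SL_n(F_w)$. By
strong approximation for the derived group of $I$, and by the Hasse
principle, $\nu$ identifies these with
$T(\bbQ)^+\backslash T(\bbA_f)/\nu(U')$. Thus \eqref{count} is also
the number of classes. Each class lies in one component, since the
$\pi_j$ induce bijections on components. Each component contains a
supersingular point. Hence each component contains exactly one class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cong}]
Clearly (i) implies (ii), and (ii) is equivalent to (iii) by
Corollary~\ref{most}. By Theorem~\ref{main} it remains to show that
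every finite quotient of $\Gamma$ is a congruence quotient.

Suppose that one is not. Shrink $U^w$ until the image of $\Gamma$ in
it is as small as possible, and pass to a simple quotient of this
image. We get a finite simple group $H$, possibly cyclic, and a map
$\rho:\Gamma\to H$ which is onto on every congruence subgroup of
$\Gamma$. The kernels of these restrictions are dense in $\SL_n(F_w)$.
Therefore
\begin{equation}
\label{onto}
\rho\text{ is onto on every congruence subgroup of }\Gamma_0 .
\end{equation}

Choose a finite Galois extension $k\subset\bbC$ of $\bbQ$ containing
$F$. Take it so large that the components $\cX_j(\bbC)$ and
$\cZ(\bbC)$ of the canonical models, the $H$-torsors $Y_j(H)$ and the
isomorphisms $\iota_j$ are defined over $k$ for $0\leq j\leq n$.
Enlarging $k$ again, we may assume that
\[
Z_G(\bbQ_\ell)\subset Z_G(\bbQ)\cdot(U\cap Z_G(\bbA_f))
\]
for almost all $\ell$ which split completely in $k$. This follows from
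class field theory, applied to the norm map to $Z_G$ from a splitting
field. Let $\cP$ be the set of places of $F^+$ above all sufficiently
large such $\ell$. It satisfies the hypotheses of (R).

Let $v\in\cP$, and let $r$ be a place of $F$ above $v$. By our choice
of $k$ the twist in \eqref{twist} is trivial at $r$. Moreover the
torsors $Y_j(H)$ and the $\iota_j$ have good reduction, defined over
$\bbF_\ell$. Each supersingular point of $X'_j$ or of $Z'$ is rational
over $\bbF_{\ell^n}$, and so has a Frobenius class in $H$. These
classes are compatible with the $\pi_j$. By Lemma~\ref{transitive}
they all equal the class of a single $g\in H$.

If $H$ is cyclic, we compose Frobenius with $g^{-1}$ and obtain a
split structure on the reduction of $Y_0(H)$. If $H$ is non-abelian
and $g\neq1$, then $g$ is not a scalar in any non-trivial irreducible
representation. Theorem~\ref{gap} at $r$ then gives
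\[
2\leq|C_H(g)|=\sum_\chi|\chi(g)|^2\leq1+\ell^{\,2-n}|H|,
\]
which is false for large $\ell$. So in both cases the reduction of
$Y_0(H)$ has a split structure.

Let $\Gamma_0[1/v]$ be the group obtained from $\Gamma_0$ by dropping
the condition at $v$. Theorem~\ref{main} at $r$ shows that the action
of $\Gamma_0$ on $H$ extends to $\Gamma_0[1/v]$. By full faithfulness
the extended action commutes with right translations. Thus
$\rho|_{\Gamma_0}$ extends to a homomorphism
$\rho_v:\Gamma_0[1/v]\to H$.

We now put the $\rho_v$ together. Let $\bG$ be the restricted product
of the groups $G_v=G_1(F^+_v)$ for $v\in\cP$, and let $\bK=\prod K_v$
be the compact open subgroup determined by $U$. Let $\Gamma_\cP$ be
obtained from $\Gamma_0$ by dropping the conditions at $\cP$. By
strong approximation it is dense in $\bG$, and it is generated by the
$\Gamma_0[1/v]$.

Take the groups $\Ker(\rho|_{\Gamma_0})\cap\bK'$, with $\bK'$ an open
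subgroup of $\bK$, as a basis of neighborhoods of $1$ in $\Gamma_\cP$.
The existence of $\rho_v$ shows that conjugation by any element of
$\Gamma_0[1/v]$ is continuous, so this is a group topology. Let
$\wt\bG$ be the completion. By \eqref{onto} the closure of $\Gamma_0$
in it is $\bK\times H$. Hence $\wt\bG$ is an extension of $\bG$ by
$H$.

Likewise $\rho_v$ identifies the closure of $\Gamma_0[1/v]$ with
$G_v\times\prod_{v'\neq v}K_{v'}\times H$. So each $G_v$ has a lifting
to $\wt\bG$ which extends that of $K_v$, and which centralizes $H$ and
$\prod_{v'\neq v}K_{v'}$. For $v\neq v'$ the commutator of two such
liftings is a bimultiplicative map to the center of $H$. It is trivial
because $G_v\simeq\SL_n(\bbQ_\ell)$ is perfect. Therefore
$\wt\bG=\bG\times H$, and the second projection extends
$\rho|_{\Gamma_0}$ to $\Gamma_\cP$.

By (R) this extension is trivial on a congruence subgroup, which
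contradicts \eqref{onto}.
\end{proof}

\begin{remarks}
{\rm a) For $n=2$ the formula for $\eps$ gives $1$, and the inequality
of Theorem~\ref{gap} says nothing. We do not know whether $\eps$ is
the best possible constant for $n\geq3$.

b) We have treated only projective varieties and split primes. At an
inert prime the supersingular locus has positive dimension, and the
geometry at Iwahori level is different.}
\end{remarks}

\begin{thebibliography}{SGA}

\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, {\em Metric spaces of
non-positive curvature}, Grundlehren Math. Wiss. 319, Springer, 1999.

\bibitem[De]{De} P.~Deligne, {\em Travaux de Shimura}, S\'eminaire
Bourbaki, Exp.~389, Lecture Notes in Math. 244, Springer, 1971,
123--165.

\bibitem[Ep]{Ep} H.~Epp, {\em Eliminating wild ramification}, Invent.
Math. 19 (1973), 235--249.

\bibitem[Ha]{Ha} R.~Hartshorne, {\em Algebraic geometry}, Graduate
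Texts in Math. 52, Springer, 1977.

\bibitem[HT]{HT} M.~Harris and R.~Taylor, {\em The geometry and
cohomology of some simple Shimura varieties}, Ann. of Math. Studies
151, Princeton Univ. Press, 2001.

\bibitem[Ic]{Ic} T.~Ichikawa, {\em The Ihara zeta functions of
algebraic groups}, RIMS K\^oky\^uroku 759.

\bibitem[Ih1]{Ih1} Y.~Ihara, {\em On modular curves over finite
fields}, in Discrete subgroups of Lie groups and applications to
moduli (Bombay, 1973), Oxford Univ. Press, 1975, 161--202.

\bibitem[Ih2]{Ih2} Y.~Ihara, {\em Congruence relations and fundamental
groups}, J. Algebra 75 (1982), 445--451.

\bibitem[Ih3]{Ih3} Y.~Ihara, {\em Shimura curves over finite fields
and their rational points}, Contemp. Math. 245 (1999), 15--23.

\bibitem[IM]{IM} Y.~Ihara and H.~Miki, {\em Criteria related to
potential unramifiedness and reduction of unramified coverings of
curves}, J. Fac. Sci. Univ. Tokyo Sect. IA 22 (1975), 237--254.

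\bibitem[It]{It} T.~Ito, {\em Hasse invariants for some unitary
Shimura varieties}, Oberwolfach Reports 2 (2005).

\bibitem[Ka]{Ka} D.~Kazhdan, {\em Some applications of the Weil
representation}, J. Analyse Math. 32 (1977), 235--248.

\bibitem[Ko]{Ko} R.~Kottwitz, {\em Points on some Shimura varieties
over finite fields}, J. Amer. Math. Soc. 5 (1992), 373--444.

\bibitem[No]{No} M.~Nori, {\em Zariski's conjecture and related
problems}, Ann. Sci. \'Ecole Norm. Sup. (4) 16 (1983), 305--344.

\bibitem[OA]{OA} OpenAI, {\em The Margulis--Platonov conjecture over
number fields}, preprint, September 2026, github.com/openai/math.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, {\em Algebraic groups
and number theory}, Academic Press, 1994.

\bibitem[Ra]{Ra} A.~Rapinchuk, {\em The congruence subgroup property
for $S$-arithmetic subgroups of simple algebraic groups when $S$ has
positive Dirichlet density}, preprint, arXiv:2603.27472.

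\bibitem[RZ]{RZ} M.~Rapoport and Th.~Zink, {\em Period spaces for
$p$-divisible groups}, Ann. of Math. Studies 141, Princeton Univ.
Press, 1996.

\bibitem[SGA]{SGA} A.~Grothendieck, {\em Rev\^etements \'etales et
groupe fondamental} (SGA~1), Lecture Notes in Math. 224, Springer,
1971.

\bibitem[Sh]{Sh} S.~W.~Shin, {\em Galois representations arising from
some compact Shimura varieties}, Ann. of Math. 173 (2011), 1645--1741.

\bibitem[TY]{TY} R.~Taylor and T.~Yoshida, {\em Compatibility of local
and global Langlands correspondences}, J. Amer. Math. Soc. 20 (2007),
467--493.

\end{thebibliography}

\end{document}
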